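\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{CCW}{Theorem (Carbery-Christ-Wright) \cite{ccw}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\title{Sharp exponents in the Uniform Sublevel Set Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Carbery, Christ and Wright showed that $D^\beta u\geq 1$ on the unit cube implies $|\{|u|\leq\varepsilon\}|\leq C\varepsilon^\delta$ uniformly in $u$, and left open whether $\delta$ can be taken to be $1/|\beta|$. For $\beta=(j,k)$ with $j\geq k$ their exponent is $1/(k(j+1))$. We prove that the supremum of the admissible exponents is $1/(j+k)$ whenever $j\geq 2k$ or $k\leq 2$, and is at least four fifths of this in all other cases. In every dimension we prove the bound $C\varepsilon^{1/|\beta|}$, without any loss, when the entries of $\beta$ decrease sufficiently quickly. We also find the sharp exponent for oscillatory integrals in the plane when $j\geq 100k^2$. No further condition is placed on the derivatives of $u$.
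\end{abstract}

\section{Introduction}
\subsection{Background}
Suppose that a real function $u$ on an interval satisfies $u^{(k)}\geq 1$. The set where $|u|\leq\varepsilon$ then has measure at most $C\varepsilon^{1/k}$, and for $k\geq 2$ van der Corput's lemma bounds the integral of $e^{i\lambda u}$ by $C\lambda^{-1/k}$. These estimates owe their usefulness to two features: the exponent is best possible, and the constant depends on $k$ alone. This paper is about keeping both features in several variables.

Throughout, $u$ is real and smooth near $Q_n=[0,1]^n$, and
$$E_\varepsilon=\{x\in Q_n:|u(x)|\leq\varepsilon\},\qquad 0<\varepsilon<1/2.$$
We write $D^\beta=\partial_{x_1}^{\beta_1}\cdots\partial_{x_n}^{\beta_n}$ and $|\beta|=\beta_1+\dots+\beta_n$. Variables in which we do not differentiate can be removed by Fubini's theorem, so we always assume $\beta_1\geq\dots\geq\beta_n\geq 1$. The basic result is the following.

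\begin{CCW}
For each $\beta$ there are $C,\delta>0$ such that $|E_\varepsilon|\leq C\varepsilon^\delta$ for all $\varepsilon$ and all $u$ with $D^\beta u\geq 1$ on $Q_n$.
\end{CCW}

Let $\delta(\beta)$ be the supremum of the exponents for which this holds. The example
\begin{equation}\label{example}
u(x)=(x_1+\dots+x_n-n/2)^{|\beta|}/|\beta|!
\end{equation}
shows that $\delta(\beta)\leq 1/|\beta|$. The proof in \cite{ccw} deals with one variable at a time, and gives an exponent governed by the product of the entries of $\beta$ instead of their sum. For $\beta=(j,k)$ it is $1/(k(j+1))$, with a logarithmic loss when $k=1$. This matches the example only for $k=1$. The same paper proves uniform decay of oscillatory integrals, with some positive exponent, when $\beta_1\geq 2$.

The exponent $1/|\beta|$ is available when the complexity of $u$ is controlled. One may assume that suitable further derivatives do not change sign \cite{ccw,cw}, or allow the constant to depend on the degree of a polynomial \cite{ccw,pss} or on the format of a Pfaffian function \cite{gressman}. Without such assumptions the problem is closely tied to extremal combinatorics, see Katz-Krop-Maggioni \cite{kkm}. Green \cite{green} places it in a hierarchy of uniform inequalities, running from oscillatory integral estimates through sublevel set estimates to lower bounds on $L^p$ means, and records that the best exponent is unknown. We are not aware of a determination of $\delta(\beta)$ in the literature for any $\beta$ with $\beta_2\geq 2$ or with $n\geq 3$.

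\textbf{Question.} For which $\beta$ does the single hypothesis $D^\beta u\geq 1$ give uniform estimates with exponent $1/|\beta|$?

\subsection{Main results}
Constants $C$ depend only on $\beta$ unless we indicate otherwise. Our first result shows that in the plane it is always the sum of the orders that matters.

\begin{thm}\label{PlaneThm}
Let $j\geq k\geq 1$ and suppose $\partial_x^j\partial_y^ku\geq 1$ on $Q_2$.
\begin{itemize}
\item[(a)] With $N=\max(j+k,\,j/2+2k)$ we have $|E_\varepsilon|\leq C\varepsilon^{1/N}\log^C(1/\varepsilon)$.
\item[(b)] If $j>4k$, then $|E_\varepsilon|\leq C\varepsilon^{1/(j+k)}$.
\item[(c)] If $(j,k)$ is $(2,2)$ or $(3,2)$, then $|E_\varepsilon|\leq C_\delta\varepsilon^\delta$ for every $\delta<1/(j+k)$.
\end{itemize}
\end{thm}

Together with the case $(1,1)$ from \cite{ccw}, this gives
$$\delta(j,k)=\frac{1}{j+k}\quad\text{if }j\geq 2k\text{ or }k\leq 2.$$
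In the remaining range $3\leq k\leq j<2k$ we do not find the exact value, but part (a) gives $\delta(j,k)\geq 4/(5(j+k))$.

The sharp estimate also holds for a family of multi-indices in each dimension.

\begin{thm}\label{HighThm}
Let $n\geq 2$ and suppose $D^\beta u\geq 1$ on $Q_n$.
\begin{itemize}
\item[(a)] If $\beta_i\geq 100\beta_{i+1}^3$ for $1\leq i<n$, then $|E_\varepsilon|\leq C\varepsilon^{1/|\beta|}$.
\item[(b)] For every $\beta$ we have $|E_\varepsilon|\leq C\varepsilon^{1/N}\log^C(1/\varepsilon)$, where
$$N=\beta_1+n6^{n-1}\sqrt{\beta_1\beta_2}\,\beta_3\cdots\beta_n.$$
\end{itemize}
\end{thm}

Finally, we have a two-dimensional van der Corput lemma.

\begin{thm}\label{OscThm}
Let $j\geq 2$, $k\geq 1$ and $N=\max(j+k,\,10k\sqrt{j})$. If $\partial_x^j\partial_y^ku\geq 1$ on $Q_2$, then for all $\delta<1/N$ and $\lambda\geq 1$,
$$\int_0^1\left|\int_0^1e^{i\lambda u(x,y)}\,dx\right|dy\leq C_\delta\lambda^{-\delta}.$$
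\end{thm}

When $j\geq 100k^2$ we have $N=j+k$, and (\ref{example}) shows that no exponent above $1/N$ is possible.

The theorems are proved in section \ref{proofs}, apart from an elementary calculation placed in Appendix \ref{treecalc}. Section \ref{disc} gives a consequence for $L^p$ means and describes a limitation of the method, and section \ref{ques} lists what is left open.

\section{Proofs of the main results}\label{proofs}
As in \cite{ccw}, the sublevel set estimates come from finding a well-spread Cartesian product inside an arbitrary set $E$ of given measure. Consider the planar case. If we first choose $k+1$ values of $y$, the set of $x$ compatible with all of them may be an interval of length $|E|^{k+1}$. Crowding $j+1$ points into that interval is what produces a product of $j$ and $k$ in the exponent.

We shall instead build the product gradually, doubling the number of points on each axis in turn. When there are $A$ points on the first axis and $B$ on the second, the total confinement that can be forced on them is $AB\log(1/|E|)$, measured in entropy. However, confining the descendants of one of the $A$ points affects only a proportion $A^{-2}$ of the eventual pairs on that axis. The two effects balance as long as $A$ and $B$ are comparable. To get the exact exponent we must also make sure that confinement already paid for is not counted again.

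All logarithms are to base $2$, and dyadic intervals are half-open.

\subsection{Reduction to grids}
Define the \emph{cost} of a finite set $\Gamma\subseteq[0,1]$ by
$$L(\Gamma)=\max_{x\in\Gamma}\sum_{x'\in\Gamma\setminus\{x\}}\log\frac{1}{|x-x'|}.$$
For $E\subseteq Q_n$, let $L_\beta(E)$ be the infimum of $\sum_iL(\Gamma_i)$ over all grids $\Gamma_1\times\dots\times\Gamma_n\subseteq E$ in which $\Gamma_i$ has $\beta_i+1$ points.

The divided difference of a function $f$ on a set $\Gamma$ of $m+1$ points is $\sum_xf(x)/\prod_{x'\neq x}(x-x')$, and equals an average of $f^{(m)}/m!$ against a probability measure depending only on $\Gamma$. Applying this in each variable on a grid in $E_\varepsilon$, we see that $D^\beta u\geq 1$ implies
\begin{equation}\label{reduction}
L_\beta(E_\varepsilon)\geq\log(1/\varepsilon)-C.
\end{equation}
This is the starting point of \cite{ccw}. From now until section \ref{osc}, $E\subseteq[0,1)^n$ is an arbitrary Borel set of measure $2^{-c}$. By (\ref{reduction}), a bound $L_\beta(E)\leq Nc+C$ for all such sets gives $|E_\varepsilon|\leq C\varepsilon^{1/N}$. An additional error $C\log(2+c)$ loses a power of $\log(1/\varepsilon)$, and an error $o(c)$ still gives every exponent below $1/N$.

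\subsection{Conditionally independent copies}
We write $H$ for the entropy of a discrete random variable, $h$ for differential entropy and $I$ for mutual information. Besides the chain rule and data processing, we use the following standard facts, for which see \cite{ct}.
\begin{itemize}
\item[(E1)] If $Z$ determines a set $R$ containing $X$, then $h(X|Z)\leq\E\log|R|$.
\item[(E2)] If $S$ is discrete, then $h(X|Z)-H(S|Z)\leq h(X|Z,S)\leq h(X|Z)$.
\item[(E3)] If $D$ is integer-valued and $a\in\mathbb{R}$, then $H(D)\leq C\log(2+\E|D-a|)$.
\item[(E4)] $\E_\PP f\leq\mathrm{KL}(\PP\|\QQ)+\log\E_\QQ2^f$, where $\mathrm{KL}$ is relative entropy.
\end{itemize}
A \emph{copy of $X$ over $Z$} is a new variable which, given $Z$, has the same law as $X$ and is independent of everything constructed before it. Building configurations from such copies is a familiar method in work on Sidorenko's conjecture, see Szegedy \cite{szegedy}. Here we must also keep track of the distances between the copies.

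Our continuous variables will lie in $[0,1)$ and have finite joint differential entropy, a property preserved by taking copies. Any two of them have $\E\log(1/|X-X'|)<\infty$ by (E4). Consequently all the entropies below are finite.

The \emph{Whitney pair} of two distinct points consists of the longest dyadic intervals $J,J'$ of equal length which contain the respective points and have disjoint closures. The gap between $J$ and $J'$ is $|J|$ or $2|J|$. Each $J$ has at most three possible partners, and both intervals lie in any dyadic interval containing the two points.

\begin{prop}\label{copy}
Let $X=(X_1,\dots,X_A)$ be a random point of a product $R=U_1\times\dots\times U_A$ of dyadic intervals determined by $Z$, and let $X'$ be a copy of $X$ over $Z$. Let $S$ list the Whitney pairs $(J_v,J_v')$ of $X_v$ and $X_v'$, and write $|J_v|=2^{-D_v}|U_v|$. Put
$$d=\E\sum_vD_v,\qquad r=H(D_1,\dots,D_A)+2A,\qquad\gamma=\E\log|R|-h(X|Z).$$
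Then $H(S|Z)\leq 2r$. Moreover, if $Z_0$ is a function of $Z$ which determines $R$, then
$$I(X';Z|X,Z_0)\leq\gamma-d+r.$$
\end{prop}
\begin{proof}
Let $\nu$ be the law of $X$ given $Z$. A value of $S$ is a pair of boxes $(J,J')$, and has conditional probability $\nu(J)\nu(J')$. Since $\sqrt{\nu(J)\nu(J')}\leq(\nu(J)+\nu(J'))/2$, the square roots of these probabilities have sum at most $3^A$ for each value of $D=(D_1,\dots,D_A)$. If $w$ is the probability mass function of $D$, Jensen's inequality gives
$$\tfrac12H(S|Z)-H(D)=\E\log\frac{w(D)}{\sqrt{\PP(S|Z)}}\leq\log 3^A,$$
which proves the first statement.

The variables $X$, $Z_0$ and $D$ confine $X'$ to a set of measure at most $3^A2^{-\sum D_v}|R|$. Hence $h(X'|X,Z_0)\leq\E\log|R|-d+r$ by (E1) and (E2). Subtracting $h(X'|X,Z)=h(X|Z)$ gives the second statement.
\end{proof}

\subsection{A doubling game}
Repeated use of Proposition \ref{copy} reduces our problem to a finite game.

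\textbf{Set-up.} A \emph{schedule} is a sequence $i_1,\dots,i_T$ in $\{1,\dots,n\}$. Let $s_t$ be the number of occurrences of $i_t$ before time $t$. We use two kinds of schedule, each with its own weights.
\begin{itemize}
\item In a \emph{long} schedule each $i$ occurs at least $\beta_i$ times, and $w_t=\beta_{i_t}4^{-s_t}$.
\item In a \emph{short} schedule each $i$ occurs exactly $\lceil\log(3\beta_i)\rceil$ times. Here $w_t=\beta_{i_t}$ if $s_t=0$, and $w_t=\frac32\beta_{i_t}4^{-s_t}$ otherwise.
\end{itemize}
A \emph{play from $c$} starts with $c_1=\dots=c_n=c$. At move $t$, with $i=i_t$, the current value of $c_i$ is split in any way as $d_t+g_t$ with $d_t,g_t\geq 0$, and the values are updated by
\begin{equation}\label{rule}
c_i\mapsto 2g_t,\qquad c_l\mapsto c_l+\min(c_l,g_t)\quad(l\neq i).
\end{equation}
The \emph{score} is $\sum_tw_td_t$. We write $G$ for the sum of $g_t$ over the $n$ moves with $s_t=0$.

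No value more than doubles in a move. Hence $G\leq Cc$, and $c_i\leq CG$ at all times after the first move of $i$. In particular $g_t\leq CG$ for all $t$, and $d_t\leq CG$ when $s_t>0$. Constants may depend on the schedule, which will itself depend only on $\beta$.

\begin{prop}\label{game}
For every long or short schedule there is a play from $c=\log(1/|E|)$ such that
$$L_\beta(E)\leq\sum_tw_td_t+C\log(2+G).$$
\end{prop}
\begin{proof}
\emph{The construction.} At each stage we have random vectors $\X_1,\dots,\X_n$, such that every point formed by taking one entry from each vector almost surely lies in $E$. We also have a discrete variable $W$ which determines, for each $l$, a product $R_l$ of dyadic intervals containing $\X_l$. Writing $\X_{-l}$ for the list of the other vectors, set
$$\bar c_l=\E\log|R_l|-h(\X_l|\X_{-l},W)\geq 0.$$
Initially $(\X_1,\dots,\X_n)$ is a uniform point of $E$, $W$ is constant and $R_l=[0,1)$. Then $\bar c_l=c+h(\X_{-l})\leq c$.

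At move $t$, with $i=i_t$, let $\X_i'$ be a copy of $\X_i$ over $Z=(\X_{-i},W)$. Denote the objects given by Proposition \ref{copy} by $S$, $\bar d_t$ and $r_t$, and put $\bar g_t=\bar c_i-\bar d_t+r_t$. Replace $\X_i$ by $(\X_i,\X_i')$, $W$ by $(W,S)$, and $R_i$ by the product of all the intervals in $S$. The enlarged grid still lies in $E$, since $(\X_i',Z)$ has the same law as $(\X_i,Z)$.

The new box has expected logarithmic volume $2(\E\log|R_i|-\bar d_t)$, and (E2) gives $h(\X_i,\X_i'|Z,S)\geq 2h(\X_i|Z)-2r_t$. So the new value of $\bar c_i$ is at most $2\bar g_t$. In particular $\bar g_t\geq 0$.

For $l\neq i$, write $Z=(\X_l,Z_0)$. As $S$ is a function of $(\X_i,\X_i')$, the value $\bar c_l$ increases by exactly $I(\X_i';\X_l|\X_i,Z_0)$. This is at most $\bar g_t$ by Proposition \ref{copy}. It is also at most
$$h(\X_i'|Z_0)-h(\X_i'|Z)=I(\X_i;\X_l|Z_0)\leq\bar c_l,$$
by (E1). Thus the barred quantities obey (\ref{rule}) as upper bounds.

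Define a play by $d_t=\min(\bar d_t,c_{i_t})$, and let $r=\sum_tr_t$. Induction on $t$, using $\bar g_t\geq 0$ for the last inequality, gives
\begin{equation}\label{compare}
\bar c_l\leq c_l+Cr,\qquad\bar g_t\leq g_t+Cr,\qquad\bar d_t\leq d_t+Cr.
\end{equation}
At the end, the entries of $\X_i$ are the leaves of a binary tree of nested Whitney pairs. Claim \ref{tree} in the appendix selects $\beta_i+1$ of these leaves and bounds their cost. Taking expectations in that bound and using (\ref{compare}), we obtain
$$L_\beta(E)\leq\sum_tw_t\bar d_t+C\leq\sum_tw_td_t+Cr.$$

\emph{The error term.} It remains to show that $r_t\leq C\log(2+G+r)$ for each $t$, since summing then gives $r\leq C\log(2+G)$. If $s_t>0$, we have $\bar d_t\leq C(G+r)$, and (E3) applies.

If $s_t=0$, then $\X_i$ is the single coordinate $X$ of the original random point, and there is a single depth $D$. Let $X'$ be the copy, and let $\Xi$ consist of the other $n-1$ coordinates of the original point. Then
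$$I(X;X'|\Xi)\leq h(X|\Xi)-h(X|Z)\leq C(G+r),$$
because the middle expression is the amount by which $\bar c_i$ has grown so far. The left side is the relative entropy of the law of $(\Xi,X,X')$ with respect to the law $\QQ$ under which $X$ and $X'$ are independent uniform points of the slice of $E$ over $\Xi$. By Fubini's theorem, $\QQ(|X-X'|\leq\rho)\leq 2\rho/|E|$. Since $|X-X'|\leq 2^{2-D}$, this gives $\QQ(D\geq c+s)\leq 2^{3-s}$. Now (E4) with $f=(D-c)_+/2$ yields
$$\E(D-c)_+\leq C(1+G+r).$$
In the other direction, $c_i\geq c$ before the first move of $i$, so $\E D\geq d_t\geq c-G$. Hence $\E|D-c|\leq C(1+G+r)$, and (E3) applies again.
\end{proof}

\subsection{Completing the proofs of Theorems \ref{PlaneThm}(a),(b) and \ref{HighThm}}
If every play of some schedule has score at most $Nc$, then Proposition \ref{game} and (\ref{reduction}) give the exponent $1/N$ with a logarithmic loss. If every play has score at most $Nc-\kappa G$ for a fixed $\kappa>0$, the error $C\log(2+G)$ is absorbed and there is no loss.

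In the plane, say that a play is in \emph{position} $(A,B)$ after $\log A$ moves of the index $1$ and $\log B$ moves of the index $2$. Given $N>0$, define
$$\Phi=\frac{N}{AB}\min(c_1,c_2)+\frac{j}{A^2}(c_1-c_2)_++\frac{k}{B^2}(c_2-c_1)_+\geq 0.$$

\begin{claim}\label{potential}
Suppose that move $t$ of a long schedule is made from a position with $jB/A+kA/B\leq N$. Then it decreases $\Phi$ by at least $w_td_t+\frac12w_t(g_t-c_l)_+$, where $l$ is the index other than $i_t$ and $c_l$ is its value before the move.
\end{claim}
\begin{proof}
By symmetry take $i_t=1$, so that $w_t=j/A^2$. As a function of $c_1$, the slope of $\Phi$ is either $j/A^2$ or $N/(AB)-k/B^2\geq j/A^2$. So lowering $c_1$ to $g_t$ decreases $\Phi$ by at least $w_td_t$, and leaves it equal to
$$\frac{N}{AB}\min(g_t,c_2)+\frac{j}{A^2}(g_t-c_2)_++\frac{k}{B^2}(c_2-g_t)_+.$$
After the move the position is $(2A,B)$. The values are $(2g_t,c_2+g_t)$ if $g_t\leq c_2$, and $(2g_t,2c_2)$ otherwise. In both cases the new $\Phi$ is the last display with its middle term halved.
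\end{proof}

\begin{proof}[Proof of Theorem \ref{PlaneThm}(a)]
Use a long schedule $1,2,1,2,\dots$. The ratio $A/B$ is always $1$ or $2$, so Claim \ref{potential} applies at every move with $N=\max(j+k,j/2+2k)$. The score is therefore at most the initial value of $\Phi$, which is $Nc$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PlaneThm}(b)]
Use a long schedule $1,1,2,1,2,\dots$. After the first move $A/B$ is always $2$ or $4$. From then on Claim \ref{potential} applies with $N=\max(j/2+2k,j/4+4k)$, and $N<j+k$ because $j>4k$.

The first move scores $j(c-g_1)$ and leaves $\Phi=Ng_1+k(c-g_1)$. Before the third move we have $c_1\leq 4g_1$. So the score is at most
$$(j+k)c-(j+k-N)g_1-\frac k2(g_3-4g_1)_+.$$
Since $G=g_1+g_3\leq 5g_1+(g_3-4g_1)_+$, this is at most $(j+k)c-\kappa G$ for some $\kappa>0$.
\end{proof}

In higher dimensions a simpler quantity suffices. For each $l$, the value of $2^{-t}c_l$ after move $t$ is non-increasing in $t$, and it drops by $2^{1-t}d_t$ when $i_t=l$. Therefore
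\begin{equation}\label{budget}
\sum_{t:\,i_t=l}2^{1-t}d_t\leq c,\qquad\sum_{t>1:\,i_t=i_1}2^{1-t}d_t\leq g_1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{HighThm}(a)]
We show by induction on $n\geq 1$ that there is a short schedule of length $T$, with $2^T\leq 6\beta_1^2$, all of whose plays have score at most $|\beta|c-\kappa G$ for some $\kappa>0$. For $n=1$ we have $2^T\leq 6\beta_1$, and $2^{t-1}w_t\leq\frac34\beta_1$ for $t>1$. So (\ref{budget}) bounds the score by $\beta_1(c-g_1)+\frac34\beta_1g_1$.

For $n>1$, take such a schedule for $\beta'=(\beta_2,\dots,\beta_n)$, with length $T'$ and constant $\kappa'$. Make $T'+1$ moves of the index $1$, then follow this schedule, then make the remaining moves of the index $1$. This is possible because $2^{T'+1}\leq 12\beta_2^2\leq\beta_1$, and we have $2^T\leq 6\beta_12^{T'}\leq 6\beta_1^2$.

Every move of the index $1$ after the first has $t\leq 2s_t$, so again $2^{t-1}w_t\leq\frac34\beta_1$. The index $1$ therefore scores at most $\beta_1c-\beta_1g_1/4$ in total.

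After $T'+1$ moves, $c_2,\dots,c_n$ have a common value $c'\leq c+2^{T'+1}g_1$, since $g_t\leq 2^{t-1}g_1$ during these moves. The next $T'$ moves form a play from $c'$ for $\beta'$. As $|\beta'|\leq 2\beta_2$, they score at most
$$|\beta'|c+24\beta_2^3g_1-\kappa'(G-g_1).$$
Since $\beta_1/4\geq 25\beta_2^3$, adding the two bounds completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HighThm}(b)]
Let $\log A_l$ be the number of moves of $l$ made before move $t$, so that $2^{t-1}=\prod_lA_l$. Form a short schedule by always choosing, among the indices with moves left, one for which $\beta_i/A_i^2$ is largest. Call this largest value $\omega$; it is non-increasing in $t$.

While $\omega>\beta_2$ only the index $1$ moves, and $2^{t-1}w_t\leq\beta_1$. When $\omega\leq\beta_2$ we have $A_l\leq 2\sqrt{\beta_l/\omega}$ for $l=1,2$. This is clear if $A_l=1$, and otherwise follows by considering the last move of $l$. Using $A_l\leq 6\beta_l$ for $l\geq 3$ and $w_t\leq\frac32\omega$, we get
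$$2^{t-1}w_t\leq 6^{n-1}\sqrt{\beta_1\beta_2}\,\beta_3\cdots\beta_n.$$
The first inequality in (\ref{budget}), summed over $l$, now bounds the score by $Nc$.
\end{proof}

\subsection{Proof of Theorem \ref{PlaneThm}(c)}
In these two cases we let the set $E$ decide which variable is copied first. We take $c$ large, and every error written $o(c)$ will be $O(\sqrt c\log c)$. For a random interval $U$ put $\ell(U)=\E\log(1/|U|)$. We need a version of Wolff's two-ends reduction \cite{wolff}.

\begin{claim}\label{local}
Let $X\in[0,1)$ satisfy $h(X|Z)\geq-Cc$. There is a dyadic interval $U\ni X$, determined by $(X,Z)$, with $\ell(U)=O(c)$ and $H(U|Z)=o(c)$, such that a copy $X'$ of $X$ over $(Z,U)$ satisfies
$$\E\log\frac{|U|}{|X-X'|}=o(c).$$
If $Z$ determines a dyadic interval containing $X$, then $U$ lies in that interval.
\end{claim}
\begin{proof}
Let $\nu$ be the law of $X$ given $Z$, with density $p$, and let $\eta=c^{-1/2}\leq 1/2$. Take $U$ to be the longest dyadic interval containing $X$ that maximises $\nu(U)|U|^{-\eta}$. It exists almost surely by the Lebesgue differentiation theorem, and the last assertion is clear.

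We have $\nu(U)\geq|U|^\eta$, so given $Z$ at most $2^{s/2}$ intervals of length $2^{-s}$ occur. The probability that $|U|=2^{-s}$ and $p(X)\leq 2^{s/4}$ is thus at most $2^{-s/4}$. It follows that $\ell(U)\leq 4\E\log_+p(X)+C=O(c)$.

Put $K=\nu(U)/\PP(U|Z)\geq 1$. Intervals of equal length are disjoint, so Jensen's inequality, used as in Proposition \ref{copy}, gives $\E\log K\leq H(|U|)=O(\log c)$. Hence $H(U|Z)\leq\eta\ell(U)+\E\log K=o(c)$.

Finally, given $(Z,U)$, maximality shows that a dyadic interval $J\subseteq U$ has probability at most $K(|J|/|U|)^\eta$. So $|X-X'|\leq 2^{-s}|U|$ with conditional probability at most $3K2^{-\eta s}$. The expectation in the statement is then at most $C(1+\E\log K)/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PlaneThm}(c)]
Let $(X,Y)$ be uniform on $E$. For a discrete variable $W$ coupled to $(X,Y)$, put $\mu_x(W)=I(X';Y|X,W)$, where $X'$ is a copy of $X$ over $(Y,W)$. Define $\mu_y(W)$ symmetrically. Both are at most $c$ when $W$ is constant. Among all couplings choose one which minimises
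$$\min\big(\mu_x(W),(j-1)\mu_y(W)\big)+\sqrt c\,H(W)$$
to within $1$. Then $H(W)=o(c)$. If the second term in the minimum is the smaller, exchange the names of the two variables. Let $a$ and $b$ now denote the orders of differentiation in $x$ and $y$, and put $\mu=\mu_x(W)$. In either case, every coupling $W'$ with $H(W')\leq H(W)+O(\log c)$ satisfies
\begin{equation}\label{mirror}
\mu_y(W')\geq\mu^*-o(c),\qquad\mu^*:=\frac{b-1}{a-1}\,\mu.
\end{equation}
From now on all entropies and copies are also conditioned on $W$. Thus $h(X|Y)$ and $h(Y|X)$ are at least $-c-o(c)$.

\emph{The construction.} Let $X_1=X$, let $X_2$ be a copy of $X$ over $Y$, and let $S=(J_1,J_2)$ be their Whitney pair. Put $d=\ell(J_1)$. Proposition \ref{copy} and (E3) give $0\leq\mu\leq c-d+C\log(2+d)+o(c)$. Hence $d=O(c)$, and
\begin{equation}\label{first}
d\leq c-\mu+o(c),\qquad H(S|Y)=o(c).
\end{equation}
We have $h(Y|X_1,X_2)\geq-c-\mu-o(c)$. Apply Claim \ref{local} to $Y$ given $(X_1,X_2)$ to obtain an interval $V$, and let $\Y$ consist of $b$ copies of $Y$ over $(X_1,X_2,V)$. Since $Y$ and $|V|$ determine $V$, we have $h(\Y|Y)\leq-b\ell(V)+o(c)$. Also $h(\Y|X_1,X_2,Y)\geq bh(Y|X_1,X_2,V)$. Therefore
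\begin{equation}\label{info}
I(X_1,X_2;\Y|Y)\leq b(c+\mu-\ell(V))+o(c).
\end{equation}
By (\ref{first}) and (\ref{info}), Claim \ref{local} applies to each $X_v$ given $Z=(Y,\Y,S)$. It yields intervals $U_v\subseteq J_v$. Take three copies of $X_v$ over $(Z,U_v)$ for $v=1,2$. Each of these forms a point of $E$ with $Y$ and with every entry of $\Y$.

We choose $a+1$ of these six copies. Let $e\leq e'$ be the two numbers $\log(|J_v|/|U_v|)$. If $a=2$, take two points from the longer $U_v$ and one from the other. Up to an error of expectation $o(c)$, the cost exceeds $a\log(1/|J_1|)$ by at most $e\leq\frac12(e+e')$. If $a=3$, take either two from each, or three from the longer and one from the other. The excess is then at most $\min(e',2e)\leq\frac23(e+e')$. With $\omega=2(a-1)/a$, we conclude that
\begin{equation}\label{total}
L_\beta(E)\leq(a-\omega)d+\frac\omega2\big(\ell(U_1)+\ell(U_2)\big)+b\ell(V)+o(c).
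\end{equation}

\emph{The lengths of the $U_v$.} Put $\kappa_v=H(U_v|Y)$. Since $H(U_v|Y,\Y)=o(c)$, and $U_v$ is determined by $X_v$ and $|U_v|$, we have $\kappa_v\leq I(X_v;\Y|Y)+o(c)$. As $X_1$ and $X_2$ are independent given $Y$, (\ref{info}) gives
\begin{equation}\label{kappa}
\kappa_1+\kappa_2\leq b(c+\mu-\ell(V))+o(c).
\end{equation}
Next, (E1) and (E2) show that
$$0\leq I(X_v;Y|U_v)\leq c+\kappa_v-\ell(U_v)+o(c).$$
The pair $(X_v,Y)$ is uniform on $E$, so we may apply (\ref{mirror}) to it with $W'=(W,|U_v|)$. If $\tilde Y$ is a copy of $Y$ over $(X_v,W')$, then
$$\mu_y(W')=I(\tilde Y;X_v|Y,W')\leq\kappa_v+I(\tilde Y;X_v|Y,U_v)\leq\kappa_v+I(X_v;Y|U_v).$$
Up to errors $o(c)$, we thus have both
$$\ell(U_v)\leq c+\kappa_v\qquad\text{and}\qquad\ell(U_v)\leq c+2\kappa_v-\mu^*.$$
Combining these with weights $\omega-1$ and $1-\omega/2$ and summing over $v$ bounds the middle term of (\ref{total}) by $\omega c+\kappa_1+\kappa_2-(2-\omega)\mu^*+o(c)$. With (\ref{first}) and (\ref{kappa}) we arrive at
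$$L_\beta(E)\leq(a+b)c+(b-a+\omega)\mu-(2-\omega)\mu^*+o(c).$$
The terms in $\mu$ and $\mu^*$ cancel for each of $(a,b)=(2,2)$, $(2,3)$ and $(3,2)$.
\end{proof}

\subsection{Proof of Theorem \ref{OscThm}}\label{osc}
Divided differences in $y$ are no longer available, since values of $e^{i\lambda u}$ can only be combined with integer exponents. As in Vinogradov's method, we use instead two $k$-tuples whose first $k-1$ power sums agree. Such tuples are the roots of two monic polynomials differing by a constant, and we first show that this constant is usually large.

\begin{claim}\label{roots}
Let $F\subseteq[0,1]$ have measure $\sigma>0$, and let $\by=(y_1,\dots,y_k)$ list $k$ independent uniform points of $F$ in increasing order. Let $\xi$ be the constant term of $P_\by(t)=\prod_l(t-y_l)$, and let $\pi\in\mathbb{R}^{k-1}$ list its other non-leading coefficients. Let $\by'$ be a copy of $\by$ over $\pi$, with constant term $\xi'$. Then for $0<\zeta\leq\sigma^k$,
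$$\PP(|\xi-\xi'|\leq\zeta)\leq C(\zeta/\sigma^k)^{1/2}\log^k(2/\zeta).$$
Moreover, if $\psi^{(k)}\geq 1$ on $[0,1]$, then $\big|\sum_l(\psi(y_l)-\psi(y_l'))\big|\geq|\xi-\xi'|/(k-1)!$.
\end{claim}
\begin{proof}
Both statements are immediate for $k=1$, so let $k\geq 2$. The set of $s$ for which $P_\by-s$ has $k$ distinct real roots $z_l(s)$ is an interval containing $0$ and $\xi-\xi'$. On it $z_l'(s)=1/P_\by'(z_l(s))$, so the roots move monotonically from $\by$ to $\by'$. The derivative of $\sum_l\psi(z_l(s))$ is the divided difference of $\psi'$ at these roots, which is at least $1/(k-1)!$. This proves the second statement.

The map $\by\mapsto(\pi,\xi)$ is injective, and its Jacobian has modulus $\mathcal V(\by)=\prod_{l<l'}|y_l-y_{l'}|$. If $p$ is the density of $\pi$, the conditional density of $\xi$ given $\pi$, evaluated at our random point, is
$$q(\by)=\frac{k!}{\sigma^k\,\mathcal V(\by)\,p(\pi)}.$$
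By symmetry we may restrict to the event $q(\by')\leq q(\by)$ at the price of a factor $2$. Hence
\begin{equation}\label{near}
\PP(|\xi-\xi'|\leq\zeta)\leq 2\E\min(1,2\zeta q(\by)).
\end{equation}
Discard the event that two of the $y_l$ are within $\zeta$ of each other, which has probability at most $k^2\zeta/\sigma$. Otherwise let $\rho_l$ be the distance from $y_l$ to its nearest neighbour, and let $J_l\ni y_l$ be the dyadic interval with $\rho_l/8<|J_l|\leq\rho_l/4$. We need two facts about the boxes $R=\prod_l\overline{J_l}$ that arise.

First, $\sum_R\PP(\by\in R)^{1/2}\leq C\log^k(2/\zeta)$. To see this, fix the lengths $|J_l|$ and the map sending each index to that of its nearest neighbour. There are $O(\log^k(2/\zeta))$ choices. Every orbit of the map ends in a pair of mutual nearest neighbours. Their intervals $J,J'$ have equal length and are within $8|J|$ of each other, so the sum of $\sigma^{-1}|F\cap J|^{1/2}|F\cap J'|^{1/2}$ over such pairs of intervals is $O(1)$. Each remaining interval is determined, up to $O(1)$ choices, by that of its nearest neighbour. This proves the first fact.

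Second, $\E[q(\by)1_R(\by)]\leq C\sigma^{-k}$. On $R$ each $|y_l-y_{l'}|$ is constant up to a bounded factor, so $\mathcal V$ is comparable to a number $\mathcal V_R$. The expectation is therefore at most $C\sigma^{-k}|\pi(R)|/\mathcal V_R$. Since $(\pi,\xi)$ are coordinates near $R$, the maximum of $\xi$ on a fibre of $\pi$ in $R$ is attained on the boundary. So $\pi(R)$ is covered by the images of the faces. On a face where $y_l$ is constant, the Jacobian of $\pi$ is, up to sign, the Vandermonde product of the other variables. The area of that face is at most $C\prod_{l'\neq l}|y_{l'}-y_l|$. Thus $|\pi(R)|\leq C\mathcal V_R$, as required.

By the Cauchy-Schwarz inequality, these facts give
$$\sum_R\E[q(\by)^{1/2}1_R(\by)]\leq C\sigma^{-k/2}\log^k(2/\zeta).$$
We finish by using $\min(1,t)\leq t^{1/2}$ in (\ref{near}).
\end{proof}

In the other variable we use the fact that a phase cannot be stationary to high order in many separated places.

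\begin{claim}\label{separated}
Let $j\geq 2$ and $|\phi^{(j)}|\geq\Lambda>0$ on $[0,1]$. Let $J_1,\dots,J_A\subseteq[0,1]$ be intervals of length $1/K<1$ at mutual distance at least $1/K$. Then
$$\Lambda\leq C_{A,K}\left(\prod_v\left|\int_{J_v}e^{i\phi}\right|\right)^{-(j+A)/A^2}.$$
\end{claim}
\begin{proof}
We may write $|\int_{J_v}e^{i\phi}|=2^{-d_v}$ with $0<d_v<\infty$. The function $\phi'$ has at most $j-1$ intervals of monotonicity. By the first derivative test, the part of $J_v$ where $|\phi'|>s$ contributes at most $C/s$ to the integral. Hence $|\phi'|\leq C2^{d_v}$ on a subset of $J_v$ of measure at least $2^{-d_v-1}$.

Put $M=(j+A)/\sum_vd_v^{-1}$, so that $M\leq(j+A)A^{-2}\sum_vd_v$. Since $\sum_v\lfloor M/d_v\rfloor\geq j$, there are integers $0\leq m_v\leq M/d_v$ with sum $j$. Choose $m_v$ points of the subset of $J_v$ just found, at mutual distance at least $2^{-d_v}/C$. The divided difference of $\phi'$ at these $j$ points gives $\Lambda\leq C_{A,K}\max_v2^{m_vd_v}\leq C_{A,K}2^M$.
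\end{proof}

\begin{proof}[Proof of Theorem \ref{OscThm}]
Let $A=\lceil\sqrt{j/2}\,\rceil$. Fix $0<\eta<1/2$ and an integer $K$ with $K^\eta\geq 4A$. We write $s\lessapprox t$ for $s\leq C_\eta\lambda^{C\eta}t$, where the exponent $C$ does not depend on $\eta$. Let $\alpha$ be the integral in the theorem. We must show that $\lambda\alpha^N\lessapprox 1$, and may assume that $\lambda$ is large and $\alpha\geq 1/\lambda$. By dyadic pigeonholing there are $\alpha_1\geq\alpha/2$ and a set $F_0$ with $\alpha\lessapprox\alpha_1|F_0|$, such that the inner integral has modulus at least $\alpha_1$ for $y\in F_0$.

We next make a broad-narrow selection in the manner of Bourgain-Guth \cite{bg}. For $y\in F_0$, choose a $K$-adic interval $U$ maximising $|U|^{-\eta}|\int_Ue^{i\lambda u}\,dx|$, and let $\rho=|U|$. Then $\rho\geq|\int_U|\geq\alpha_1\rho^\eta$, so $\rho\geq\alpha_1^2$. Each child $J$ of $U$ has $|\int_J|\leq K^{-\eta}|\int_U|$. It follows that at least $K^\eta/2\geq 2A$ children have $|\int_J|\geq|\int_U|/(2K)$. Among them are $A$ pairwise non-adjacent children $J_1,\dots,J_A$. On each of these the average of $e^{i\lambda u}$ has modulus at least
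$$\theta=\alpha_1\rho^{\eta-1}/2\in[\alpha_1/2,1].$$
Pigeonholing first $\rho$ and then the intervals, we may take them to be the same for all $y$ in a set $F$ whose measure $\sigma$ satisfies $\sigma\geq\rho|F_0|/(C_\eta\log\lambda)$.

Let $\bx$ be uniform on $J_1\times\dots\times J_A$. Choose a unimodular function $b$ so that
$$f_\bx(y)=b(y)\exp\Big(i\lambda\sum_vu(x_v,y)\Big)$$
satisfies $\E_\bx f_\bx(y)\geq\theta^A$ on $F$. With $\by$ and $\by'$ as in Claim \ref{roots}, Jensen's inequality gives
$$\E_\bx\E\prod_lf_\bx(y_l)\overline{f_\bx(y_l')}=\E_\bx\E\Big|\E\Big[\prod_lf_\bx(y_l)\,\Big|\,\pi\Big]\Big|^2\geq\E_\bx\big|\E_{y\in F}f_\bx(y)\big|^{2k}\geq\Theta,$$
where $\Theta=\theta^{2kA}$. Put $\zeta=\sigma^k\Theta^2\lambda^{-\eta}$, which is at least $\lambda^{-C}$. By Claim \ref{roots}, $\PP(|\xi-\xi'|\leq\zeta)\leq\Theta/2$. So we can fix $\by$ and $\by'$ with $|\xi-\xi'|>\zeta$ for which the phase
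$$\phi(x)=\lambda\sum_l\big(u(x,y_l)-u(x,y_l')\big)$$
satisfies $\prod_v\big||J_v|^{-1}\int_{J_v}e^{i\phi}\big|\geq\Theta/2$.

The second statement of Claim \ref{roots}, with $\psi=\partial_x^ju(x,\cdot)$, gives $|\phi^{(j)}|\geq\lambda\zeta/(k-1)!$. Rescaling $U$ to $[0,1]$ and applying Claim \ref{separated}, we obtain $\lambda\zeta\rho^j\lessapprox\Theta^{-(j+A)/A^2}$. Therefore
$$\lambda\rho^{j+k}|F_0|^k\theta^{4kA+2k(j+A)/A}\lessapprox 1.$$
The exponent of $\theta$ is at most $k(4\sqrt{2j}+6)\leq 10k\sqrt j$. Since $\rho$, $|F_0|$ and $\theta$ are at most $1$, we get $\lambda(\rho\theta|F_0|)^N\lessapprox 1$. Finally $\alpha\lessapprox\alpha_1|F_0|\lessapprox\rho\theta|F_0|$.
\end{proof}

\section{Further comments and results}\label{disc}
\subsection{Negative powers of $u$}
Green \cite[section 3.4]{green} relates uniform sublevel set estimates to uniform lower bounds on the $L^p$ means with $p<0$. Our theorems determine the exact range of such bounds in the following cases.

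\begin{cor}
Suppose that $\beta=(j,k)$ with $j\geq 2k$ or $k\leq 2$, or that $\beta$ is as in Theorem \ref{HighThm}(a). For $s>0$, the integrals $\int_{Q_n}|u|^{-s}$ are bounded uniformly over all $u$ with $D^\beta u\geq 1$ if and only if $s<1/|\beta|$.
\end{cor}
\begin{proof}
If $s<1/|\beta|$, choose $\delta\in(s,1/|\beta|)$ and sum the sublevel set estimate over dyadic values of $\varepsilon$. If $s\geq 1/|\beta|$, the integral diverges for the function (\ref{example}).
\end{proof}

\subsection{A limitation of grids}
The proofs of Theorems \ref{PlaneThm} and \ref{HighThm} use the function $u$ only through (\ref{reduction}). Any argument of this kind requires some restriction on $\beta$ to reach $1/|\beta|$. Menezes \cite{menezes} constructs, for each power $M$ of $16$, a set of $M^{11/4}$ points in $\{1,\dots,M\}^3$ containing no $2\times2\times2$ grid. Replacing each point by a cube of side $1/M$ gives a set $E\subseteq Q_3$ with $c=\frac14\log M$, in which every such grid has a side shorter than $1/M$. Thus $L_{(1,1,1)}(E)\geq 4c$, and grids alone cannot give an exponent above $1/4$ for $\partial_x\partial_y\partial_z$.

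\section{Some questions}\label{ques}
The most immediate problem is to finish the planar case.

\textbf{Question.} Is $\delta(j,k)=1/(j+k)$ when $3\leq k\leq j<2k$?

The restriction $j\geq 2k$ comes from the position $(2,1)$, where Claim \ref{potential} requires $N\geq j/2+2k$. The proof of Theorem \ref{PlaneThm}(c) shows that this loss can sometimes be recovered by comparing the two possible first moves, but we have not been able to do so in general.

For oscillatory integrals the gap is wider. When $j=k$, Theorem \ref{OscThm} gives an exponent of order $k^{-3/2}$, while the sublevel set exponent has order $k^{-1}$. It would be interesting to know whether these two levels of the hierarchy really have different exponents.

Finally, in a fixed dimension $n\geq 3$, is $|\beta|\delta(\beta)$ bounded away from zero? For $\beta=(k,k,k)$, Theorem \ref{HighThm}(b) and (\ref{example}) place $1/\delta(\beta)$ between constant multiples of $k$ and $k^2$.

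\appendix
\section{Choosing points from a tree}\label{treecalc}
Let $U_w$ be dyadic intervals indexed by the binary words $w$ of length at most $q$, with $U_\emptyset=[0,1)$. Suppose that for $|w|<q$ the intervals $U_{w0}$ and $U_{w1}$ form a Whitney pair inside $U_w$, of length $2^{-D_w}|U_w|$. Suppose we are given a point $x_v\in U_v$ for each word $v$ of length $q$. Put $\Delta_s=\sum_{|w|=s}D_w$ for $0\leq s<q$. In the proof of Proposition \ref{game}, the tree of the index $i_t$ has $\E\Delta_{s_t}=\bar d_t$.

\begin{claim}\label{tree}
Let $m\geq 1$. If $q\geq m$, some set $\Gamma$ of $m+1$ of the points $x_v$ has
$$L(\Gamma)\leq m\sum_{s\geq 0}4^{-s}\Delta_s.$$
If $2^q\geq 3m$, some such set has
$$L(\Gamma)\leq m\Delta_0+\frac32m\sum_{s\geq 1}4^{-s}\Delta_s+C_q.$$
\end{claim}
\begin{proof}
We prove the first statement by induction on $q$, allowing also $m=0$, since a single point has cost $0$. The case $q=1$ is clear. For $q>1$ the sum equals $\Delta_0+(\mathcal E_0+\mathcal E_1)/4$, where $\mathcal E_0,\mathcal E_1>0$ are the corresponding sums for the two subtrees, rescaled to $[0,1)$. The numbers $m\mathcal E_1/(\mathcal E_0+\mathcal E_1)$ and $m\mathcal E_0/(\mathcal E_0+\mathcal E_1)$ have integer parts with sum at least $m-1$. So for $m\geq 1$ there are integers $m_0,m_1\geq 0$ with $m_0+m_1=m-1$ and
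$$m_a\mathcal E_a\leq\frac{m\mathcal E_0\mathcal E_1}{\mathcal E_0+\mathcal E_1}\leq\frac m4(\mathcal E_0+\mathcal E_1),\qquad a=0,1.$$
Use the inductive hypothesis to choose $m_a+1$ points from subtree $a$. The union has cost at most $m\Delta_0+\max_am_a\mathcal E_a$, as required.

The second statement follows Fekete's comparison of the transfinite diameter with the Chebyshev constant \cite{fekete}. Let $M=2^q$ and $\mathcal E=\sum_{s\geq 1}4^{-s}\Delta_s$. Dilate by $2^{\Delta_0-2}$ and translate so that all the points lie in $[0,1]$. This lowers the cost of each set of $m+1$ points by $m(\Delta_0-2)$. Now $\log(1/|x_v-x_{v'}|)$ is at most $2$ plus the sum of $D_w$ over the non-empty common prefixes $w$ of $v$ and $v'$. A word of length $s$ is a common prefix of at most $M^24^{-s}/2$ pairs. So the product $\mathcal V$ of all mutual distances satisfies
$$\log(1/\mathcal V)\leq M^2(2+\mathcal E)/2.$$
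Choose $\Gamma$ to maximise the product of mutual distances among sets of $m+1$ points. Let $x_*$ attain the maximum in the definition of $L(\Gamma)$, and let $P$ be the monic polynomial with roots $\Gamma\setminus\{x_*\}$. By maximality, $|P(x_v)|\leq|P(x_*)|=2^{-L(\Gamma)}$ for every $v$.

Compute the Vandermonde determinant of all $M$ points using the monic polynomials $t^aP(t)^b$ with $0\leq a<m$ and $a+bm<M$. This gives
$$\log(1/\mathcal V)\geq L(\Gamma)\sum_{l=0}^{M-1}\lfloor l/m\rfloor-\log M!.$$
The sum is at least $M(M-m)/(2m)\geq M^2/(3m)$. Hence $L(\Gamma)\leq\frac32m\mathcal E+C_q$ after the dilation, and undoing the dilation completes the proof.
\end{proof}

\end{document}
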